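\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\om{\omega}
\def\Om{\Omega}
\def\vt{\vartheta}
\def\Rr{\mathbb R}
\def\Zz{\mathbb Z}
\def\To{\mathrm T}
\def\Im{\operatorname{Im}}

\title{Instability of Periodic Waves in Fermi--Pasta--Ulam--Tsingou Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fermi--Pasta--Ulam--Tsingou lattice carries exact periodic traveling waves that are close to the cnoidal waves of the KdV equation. They were constructed by Friesecke and Mikikits-Leitner, and the stability of their KdV counterparts suggests that they are stable too. We prove that they are linearly and nonlinearly unstable for every analytic potential other than Toda's, and we find the leading term of the growth rate. The same dichotomy holds for waves of small amplitude in an explicit range of wave numbers. The instability comes from a resonance with a wave that travels in the opposite direction. We also use this resonance to show that, apart from the Toda and harmonic lattices, the only conserved quantities with analytic quasi-local densities are stretch, momentum and energy.
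\end{abstract}

\maketitle

\section{Introduction}

We consider a chain of equal masses joined by identical springs with potential $V$. The stretches $r_j$ and the velocities $v_j$ satisfy
\begin{equation}\label{fpu}
\dot r_j=v_{j+1}-v_j,\qquad \dot v_j=V'(r_j)-V'(r_{j-1}),\qquad j\in\Zz .
\end{equation}
This is the lattice of Fermi, Pasta, Ulam and Tsingou \cite{FPUT}. Its long waves are described by the KdV equation \cite{ZK,SW}, and it has exact traveling waves that correspond to both of the basic KdV waves. The lattice solitary waves were proven to be stable by Friesecke and Pego \cite{FP}; see also \cite{Miz}. Periodic traveling waves were constructed in \cite{FV,Iooss}, and Friesecke and Mikikits-Leitner \cite{FML} found those that converge to the KdV {\it cnoidal waves}.

The stability of the periodic waves has remained open. For KdV itself, cnoidal waves are orbitally stable under perturbations of the same period \cite{ABS} and spectrally stable under all bounded perturbations \cite{BD}. Their nonlinear stability under localized perturbations is the subject of the recent paper \cite{BdR}. The analogy with KdV led the authors of \cite{FML} to suggest long-time stability on the lattice. On the other side, the instability results that we know concern special standing modes of finite chains \cite{PR}, or modulational instabilities found formally or numerically \cite{DO,DH}. In this paper we show that the lattice cnoidal waves are unstable unless the lattice is the integrable one of Toda \cite{Toda}.

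Let us fix the parameters. The potential is real analytic near $0$, with $V(0)=V'(0)=0$ and $V''(0)=1$. Put $\alpha=V'''(0)$. The {\it tangent Toda potential} $V_\To$ has the same normalization and satisfies $V_\To''(r)=e^{\alpha r}$. It is harmonic if $\alpha=0$. If $V\ne V_\To$, there are unique $N\ge2$ and $\gamma\ne0$ such that
\begin{equation}\label{defN}
V''(r)=e^{\alpha r}+\frac{\gamma}{N!}\,r^N+O(r^{N+1}).
\end{equation}
For a generic potential, and for the cubic and quartic potentials of \cite{FPUT}, we have $N=2$ and $\gamma=V''''(0)-\alpha^2$.

A {\it periodic wave} is a solution with $r_j=R(kj-\mu t)$, where $R$ has period $2\pi$. We perturb $r_j$ by $e^{i(\theta j-\Om t)}u(kj-\mu t)$, where $u$ has period $2\pi$ and the Floquet exponent $\theta$ is real. The wave is {\it spectrally unstable} if the linearized equations have such a solution with $\Im\Om>0$. At zero amplitude the eigenvalues are
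\[
\Om=-n\mu\pm\om(\theta+nk),\quad n\in\Zz,\qquad\text{where }\ \om(p)=2\sin(p/2).
\]

The cnoidal profiles are parametrized by $\sigma>1/12$. For each such $\sigma$, let $U$ be the even solution of
\begin{equation}\label{kdv}
-\tfrac1{12}U''+\sigma U=\tfrac12U^2
\end{equation}
that has minimal period $2\pi$ and a maximum at $0$. If $\alpha\neq0$ and $k$ is small, the lattice has a periodic wave with
\begin{equation}\label{cnoidal}
\alpha R=k^2\big(U+o(1)\big),\qquad \mu=ck,\qquad c^2=1+\sigma k^2 .
\end{equation}
These are the waves of \cite{FML}. Our main result is the following.

\begin{theo}\label{theo:main}
Let $\alpha\ne0$ and $\sigma>1/12$. If $V=V_\To$, the waves \eqref{cnoidal} are spectrally stable. If $V\ne V_\To$, they are spectrally unstable for all sufficiently small $k>0$.

More precisely, in the second case there are infinitely many real numbers $\nu\neq0$, each with a constant $\Gamma_\nu>0$, that have the following property. For all sufficiently small $k$ there are a Floquet exponent $\theta=-(\frac12\nu+o(1))k^3$ and an eigenvalue $\Om$ with
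\[
\Im\Om=\big(\Gamma_\nu+o(1)\big)\,k^{2N+2}\qquad\text{as }k\to0 .
\]
\end{theo}

The numbers $\nu$ are frequencies of the linearized KdV equation, and $\Gamma_\nu$ is given in \eqref{Gamma}. The growth rate is generically of order $k^6$. It is therefore invisible on the time scale $k^{-3}$ of the KdV approximation.

Next we fix $k$ and let the amplitude be small, so that $R=\eps\cos x+O(\eps^2)$. Now $\alpha=0$ is allowed. Let $k_N$ be the root in $(0,2\pi/N)$ of $N\om(k)=4\cos(Nk/4)$. In particular $k_2=\pi/2$. For $0<k<k_N$ the {\it resonance condition}
\begin{equation}\label{res}
\om(\theta_*)+\om(\theta_*+Nk)=N\om(k)
\end{equation}
has a unique solution $\theta_*\in(0,\pi-Nk/2)$.

\begin{theo}\label{theo:small}
If $V=V_\To$, the waves of small amplitude are spectrally stable for every $k\in(0,2\pi)$. If $V\ne V_\To$ and $0<k<k_N$, then for all small $\eps\ne0$ there are a Floquet exponent $\theta=\theta_*+o(1)$ and an eigenvalue $\Om$ with
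\[
\Im\Om=\frac{|\gamma|\sqrt{\om(\theta_*)\,\om(\theta_*+Nk)}}{2^{N+1}N!}\,|\eps|^N\big(1+o(1)\big).
\]
\end{theo}

Thus the Toda and harmonic lattices are characterized by the stability of their small periodic waves. All the unstable waves above are also nonlinearly unstable under square summable perturbations; see Corollary \ref{cor:nonlinear}.

The same resonance obstructs conservation laws. Write $X_j=(r_j,v_j)$. By a {\it quasi-local density} we mean a series
\begin{equation}\label{density}
q(X)=\sum_{m\ge0}\ \sum_{j_1,\dots,j_m}K_m(j_1,\dots,j_m)[X_{j_1},\dots,X_{j_m}],\qquad
\sum_{m\ge0}\rho^m\sum_{j_1,\dots,j_m}|K_m(j_1,\dots,j_m)|<\infty,
\end{equation}
where $\rho>0$ and each $K_m(j_1,\dots,j_m)$ is an $m$-linear form on $\Rr^2$. Every analytic function of finitely many sites is of this form. We call $q$ {\it conserved} if, for every $J$, the sum $\sum_{j=1}^Jq(X_{\cdot+j})$ is a first integral of \eqref{fpu} on small sequences of period $J$.

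\begin{theo}\label{theo:charges}
Let $V\ne V_\To$ and let $q$ be a conserved quasi-local density. There are constants $c_0,\dots,c_3$ such that, for every $J$ and every small sequence of period $J$,
\[
\sum_{j=1}^Jq(X_{\cdot+j})=\sum_{j=1}^J\Big\{c_0+c_1r_j+c_2v_j+c_3\big(\tfrac12v_j^2+V(r_j)\big)\Big\}.
\]
\end{theo}

\begin{rema}
The Toda lattice has infinitely many local conservation laws \cite{Fla}. The absence of further conserved fields in other anharmonic chains is a basic assumption of their hydrodynamic theory \cite{Spohn}. Lattices that have local conservation laws of high order were classified by the symmetry method \cite{Yam}. Theorem \ref{theo:charges} excludes even one additional law, and it allows densities of infinite range with merely summable coefficients. Its proof is a rigorous form of the argument of Zakharov and Schulman \cite{ZS}. It says nothing about densities that are only square integrable for a Gibbs measure.
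\end{rema}

\begin{rema}
We do not treat waves of large amplitude, or small waves with $k\ge k_N$.
\end{rema}

Our method is the one used by Creedon, Nguyen and Strauss \cite{CNS} for the transverse instability of Stokes waves. A free wave number of the perturbation is tuned so that two eigenvalues of opposite Krein signature collide \cite{MS}. The problem then reduces to a $2\times2$ matrix, and instability follows if one off-diagonal coefficient is not zero. For water waves this coefficient has been studied by long explicit expansions \cite{CNS,BCMV,BMR}. Here the free wave number is $\theta$, and the coefficient has arbitrarily high order. We find it without any expansion, by subtracting the Toda lattice, for which it must vanish. The comparison with the tangent Toda lattice is a familiar idea in the study of thermalization \cite{BCP}.

The cnoidal waves require two further steps. They are not small on the KdV scale, so the colliding modes are a mode of the linearized KdV equation and a very long wave that moves backward. The expected leading term of their coupling cancels, and we control this cancellation by an exact identity. To see that the next term survives, we use the poles of $U$ in the complex plane.

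In Section 2 we construct the waves and linearize around them. Section 3 treats the resonances and the reduction to $2\times2$ matrices. The off-diagonal coefficients are computed in Section 4. Theorems \ref{theo:main} and \ref{theo:small} are proven in Section 5, and Theorem \ref{theo:charges} in Section 6.

\section{Perturbations of periodic waves}

\subsection{Periodic waves}
Functions of $x$ have period $2\pi$. We write $D=-i\partial_x$, $f_n$ for the Fourier coefficients of $f$, and $\Pi f=f-f_0$. We use the {\it bilinear} pairing $(f,g)=\sum_nf_ng_n$. Fourier multipliers, and multiplication by even functions, are symmetric for this pairing. A superscript $\To$ marks quantities associated with $V_\To$.

A periodic wave is a solution of
\begin{equation}\label{wave}
\mu^2D^2R=\om(kD)^2V'(R).
\end{equation}
The velocities are recovered from \eqref{fpu} as periodic functions of $kj-\mu t$. We will use repeatedly the inequality
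\begin{equation}\label{subadd}
|\om(p+q)|<|\om(p)|+|\om(q)|\qquad\text{if }\om(p)\om(q)\ne0 .
\end{equation}
In the next two propositions the profiles are estimated in $H^2$.

\begin{prop}\label{prop:small}
Let $0<k<2\pi$. For small $\eps$, equation \eqref{wave} has an even solution with $R_0=0$, $R=\eps\cos x+O(\eps^2)$ and $\mu=\om(k)+O(\eps)$, which depends continuously on $k$. Under \eqref{defN},
\[
R-R^\To=O(\eps^{N+1}),\qquad \mu-\mu^\To=O(\eps^N).
\]
\end{prop}

\begin{proof}
Put $R=\eps(\cos x+y)$, where $y$ is even and $y_0=y_{\pm1}=0$. The equation becomes
\[
\mu^2(\cos x+y)=D^{-2}\om(kD)^2\,\eps^{-1}V'\big(\eps(\cos x+y)\big).
\]
By \eqref{subadd}, $\sup_{n\ge2}|\om(nk)|/n<\om(k)$. So the derivative with respect to $(\mu^2,y)$ is invertible at $\eps=0$, and the implicit function theorem applies. The right sides for $V$ and $V_\To$ differ by $O(\eps^N)$, which gives the estimates.
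\end{proof}

For the long waves we need two classical facts about \eqref{kdv}; see \cite{ABS,FML}. The first is that $U=\sigma-\wp(x-x_0)$, where $\wp$ is a Weierstrass function and $x_0\notin\Rr$. The second is that the periodic kernel of the Lam\'e operator
\[
L=\tfrac1{12}D^2+\sigma-U
\]
is spanned by the odd function $U'$.

Let $\alpha\ne0$, $c^2=1+\sigma k^2$ and $\mu=ck$. We introduce
\begin{equation}\label{YfA}
Y=\frac{\alpha R}{k^2},\qquad f=\frac{\alpha V'(R)}{k^2},\qquad A=\frac{V''(R)-1}{k^2},\qquad S(z)=\frac{\om(z)}z .
\end{equation}
Then \eqref{wave} is implied by
\begin{equation}\label{waveY}
c^2Y=S(kD)^2f .
\end{equation}

\begin{prop}\label{prop:long}
For small $k>0$, equation \eqref{waveY} has an even solution $Y$ that depends continuously on $k$. The functions $Y,f,A$ tend to $U$ as $k\to0$. For the Toda lattice $A^\To=f^\To$. Under \eqref{defN}, both $f-f^\To$ and $A-A^\To$ are $O(k^{2N-2})$, and
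\begin{equation}\label{defect}
A-f=\frac{\gamma}{N!\,\alpha^N}\,k^{2N-2}\,Y^N+O(k^{2N}).
\end{equation}
\end{prop}

\begin{proof}
Write $f=Y+k^2\mathcal N_k(Y)$, so that $\mathcal N_k(Y)=\frac12Y^2+O(k^2)$ and $A=\mathcal N_k'(Y)$. Equation \eqref{waveY} reads
\[
Y=G_k\,\mathcal N_k(Y),\qquad G_k=\frac{k^2S(kD)^2}{c^2-S(kD)^2}.
\]
Since $S(z)^{-2}\ge1+z^2/12$, the symbol of $G_k$ lies between $0$ and $(\sigma+n^2/12)^{-1}$. It converges to the latter for each $n$, hence uniformly in $n$. At $k=0$ we recover \eqref{kdv}. The derivative of the equation at $U$ is $G_0L$, which is invertible on even functions. So the implicit function theorem gives $Y$.

Because $\mathcal N_k-\mathcal N_k^\To=O(k^{2N-2})$ together with its derivatives, we have $Y-Y^\To=O(k^{2N-2})$, and likewise for $f$ and $A$. Finally, $k^2(A-f)=(V''-1-\alpha V')(R)$. This function of $R$ is zero for $V_\To$ and equals $\gamma R^N/N!+O(R^{N+1})$ for $V$.
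\end{proof}

\subsection{The instability problem}
Let $a=V''(R)$, an even function. We linearize \eqref{fpu}, eliminate the velocities, and insert the perturbation $e^{i(\theta j-\Om t)}u(kj-\mu t)$. The result is
\begin{equation}\label{eig}
(\Om+\mu D)^2u=\om(\theta+kD)^2(au).
\end{equation}
If $\Om\notin\Rr$, then $\Om+\mu D$ is invertible. In that case every solution of \eqref{eig} is smooth and determines a velocity perturbation of the same form.

\begin{defi}
The wave is spectrally unstable if \eqref{eig} has a solution $u\ne0$ with $\theta\in\Rr$ and $\Im\Om>0$. Otherwise it is spectrally stable.
\end{defi}

\begin{lemm}\label{lemm:toda}
If $V=V_\To$, the waves of Propositions \ref{prop:small} and \ref{prop:long} are spectrally stable.
\end{lemm}

\begin{proof}
If $\alpha=0$, then $a=1$ and all eigenvalues are real. So let $\alpha\ne0$, and suppose there is an eigenvalue with $\Im\Om>0$.

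The difference of the two sides of \eqref{eig} is a Fredholm operator from $H^2$ to $L^2$. It is holomorphic in $\Om$, invertible for large $\Im\Om$, and norm continuous in $(k,\theta)$. Hence the eigenvalue is isolated and persists under small changes of $k$ and $\theta$, by the operator form of Rouch\'e's theorem \cite{GS}. We may thus assume that $k$ and $\theta$ are rational multiples of $2\pi$. Then the wave and the perturbation have a common period $J$ in $j$. So the Toda lattice with $J$ particles has a linearized solution that grows exponentially.

Henrici and Kappeler \cite{HK} proved that this lattice has global real analytic Birkhoff coordinates. These consist of two Casimirs and $J-1$ Cartesian pairs, and the Hamiltonian depends only on the Casimirs and on the actions of the pairs. The flow rotates each pair at a constant rate determined by these conserved quantities. Its orbits are therefore bounded, and its linearization grows at most linearly in time. This is a contradiction.
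\end{proof}

\section{Resonance conditions and reduction to two modes}

\subsection{The reduced equation}
In both regimes we will arrive at the determinant of a symmetric $2\times2$ matrix,
\begin{equation}\label{det}
d_1d_2-e^2=0 .
\end{equation}
Its entries are functions of a frequency $w$ and a Floquet exponent $\vt$.

\begin{lemm}\label{lemm:two}
Let $d_1,d_2,e$ be holomorphic in a fixed complex neighborhood of $(w_*,\vt_*)\in\Rr^2$ and real for real arguments. Suppose that they depend on a small parameter, and that $d_j\to d_j^0$ and $e\to0$ uniformly as it tends to zero. Assume that $d_1^0,d_2^0$ vanish at $(w_*,\vt_*)$, that their differentials $\Lambda_1,\Lambda_2$ at that point are linearly independent, and that
\[
P:=-\partial_wd_1^0\;\partial_wd_2^0\,\big|_{(w_*,\vt_*)}>0 .
\]
\begin{itemize}
\item[(i)] The functions $d_1,d_2$ have a unique common zero $(w',\vt')$ near $(w_*,\vt_*)$. It is real and tends to $(w_*,\vt_*)$. A uniform change of $d_1,d_2$ of small size $\eta$ moves it by $O(\eta)$.
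\item[(ii)] If $e':=e(w',\vt')\ne0$, then \eqref{det} has a solution with $\vt=\vt'$ and
\[
w=w'+i|e'|P^{-1/2}\big(1+o(1)\big).
\]
\end{itemize}
\end{lemm}

\begin{proof}
By Cauchy's estimates the derivatives converge as well. So (i) follows from the inverse function theorem. For (ii), put $(w,\vt)=(w',\vt')+|e'|(\xi,s)$ and divide \eqref{det} by $e'^2$. Since $\nabla e\to0$, the equation converges locally uniformly to
\begin{equation}\label{limit}
\Lambda_1(\xi,s)\,\Lambda_2(\xi,s)=1 .
\end{equation}
For $s=0$ this is $-P\xi^2=1$. Now apply Hurwitz's theorem.
\end{proof}

The condition $P>0$ says that the two modes have opposite Krein signatures.

\subsection{Waves of small amplitude}
Let $0<k<k_N$. The left side of \eqref{res} is $4\sin(\frac12\theta_*+\frac14Nk)\cos(\frac14Nk)$. As $\theta_*$ runs over $[0,\pi-Nk/2]$, it increases from $\om(Nk)<N\om(k)$ to $4\cos(Nk/4)>N\om(k)$. So $\theta_*$ exists and is unique. Put
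\[
p_*=\theta_*+Nk,\qquad \Om_*=-\om(\theta_*).
\]
Note that $\om(\theta_*+nk)>0$ for $0\le n\le N$.

\begin{lemm}\label{lemm:nonres}
The equality $|\Om_*+n\om(k)|=|\om(\theta_*+nk)|$ holds only for $n=0$ and $n=N$.
\end{lemm}

\begin{proof}
We use \eqref{subadd} and \eqref{res}. If $n<0$, then $|\om(\theta_*+nk)|<\om(\theta_*)+|n|\om(k)$. If $n>N$, then
\[
|\om(\theta_*+nk)|<\om(p_*)+(n-N)\om(k)=\Om_*+n\om(k).
\]
If $0<n<N$, then
\[
\om(p_*)<\om(\theta_*+nk)+(N-n)\om(k),\qquad \om(\theta_*)<\om(\theta_*+nk)+n\om(k).
\]
Together these give $|\Om_*+n\om(k)|<\om(\theta_*+nk)$.
\end{proof}

The function $u=\om(\theta+kD)z$ solves \eqref{eig} if $Mz=0$, where
\[
M=(\Om+\mu D)^2-\om(\theta+kD)\,a\,\om(\theta+kD):\ H^2\to L^2 .
\]
The matrix of $M$ in the Fourier basis is symmetric, and it is real for real $(\Om,\theta)$. It is diagonal at $\eps=0$. Let $I=\{0,N\}$ and let $I'$ be its complement in $\Zz$. By Lemma \ref{lemm:nonres}, the block $M_{I'I'}$ is invertible for small $\eps$ and $(\Om,\theta)$ near $(\Om_*,\theta_*)$. So $M$ has a kernel exactly when the matrix
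\begin{equation}\label{schur}
\begin{pmatrix}d_1&e\\e&d_2\end{pmatrix}:=M_{II}-M_{II'}M_{I'I'}^{-1}M_{I'I}
\end{equation}
is singular. A kernel vector is concentrated on the modes in $I$, so that $u\ne0$.

As $\eps\to0$ we have $e=O(\eps)$, and
\[
d_1^0=\Om^2-\om(\theta)^2,\qquad d_2^0=\big(\Om+N\om(k)\big)^2-\om(\theta+Nk)^2 .
\]
Their gradients in $(\Om,\theta)$ at the resonance are $-2\om(\theta_*)\,(1,\cos\frac{\theta_*}2)$ and $2\om(p_*)\,(1,-\cos\frac{p_*}2)$. These are independent because
\[
\cos\tfrac{\theta_*}2+\cos\tfrac{p_*}2=2\cos\big(\tfrac12\theta_*+\tfrac14Nk\big)\cos\tfrac14Nk>0 .
\]
Thus Lemma \ref{lemm:two} applies in the variables $(\Om,\theta)$, with
\begin{equation}\label{Psmall}
P=4\,\om(\theta_*)\,\om(p_*).
\end{equation}

\subsection{The modes of the linearized KdV equation}
Let $L^2_0$ be the space of functions of mean zero. The frequencies $\nu$ of the linearized KdV equation are defined by
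\begin{equation}\label{kdvmode}
\Pi L\phi+2\nu D^{-1}\phi=0,\qquad \phi\in L^2_0 .
\end{equation}

\begin{lemm}\label{lemm:kdv}
Let $N\ge2$. There are infinitely many real $\nu\ne0$ for which the solutions of \eqref{kdvmode} are spanned by one function $\phi^0$ such that its Fourier coefficients are real, $(\phi^0,\phi^0)=1$, and
\[
E:=(L\phi^0,\phi^0)>0,\qquad (U^N,\phi^0)\ne0 .
\]
\end{lemm}

\begin{proof}
{\bf 1.} Equation \eqref{kdvmode} says that $-2\nu$ is an eigenvalue of $\mathcal A=DL$ on $L^2_0$. We compare $\mathcal A$ with $\mathcal A_0=D^3/12$. Let $z$ be large and outside the disjoint discs $|z-m^3/12|<m^2/16$, $m\in\Zz$. Then
\[
\|(\mathcal A-\mathcal A_0)(\mathcal A_0-z)^{-1}\|\le C\sup_{m\ne0}\frac{|m|}{|m^3/12-z|}\le C|z|^{-1/3}.
\]
Hence $\|(\mathcal A-z)^{-1}\|\le C|z|^{-2/3}$ for such $z$. Comparing Riesz projections, we see that each disc with large $|m|$ contains exactly one eigenvalue $z_m$. It is algebraically simple, and its normalized eigenvector is $\phi^{(m)}=e^{imx}+O(1/|m|)$ in $L^2$. Only finitely many other eigenvalues exist.

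The matrix of $\mathcal A$ is real. So $z_m$ is real, and $\phi^{(m)}$ may be taken with real coefficients. Moreover $(L\phi^{(m)},\phi^{(m)})\ge m^2/24-C>0$ for large $|m|$.

{\bf 2.} Suppose that $(U^N,\phi^{(m)})=0$ for all but finitely many $m$, and let $g=D(U^N)$. The transpose of $\mathcal A$ is $\Pi LD$, and its eigenvector for $z_m$ is $D^{-1}\phi^{(m)}$. So the residue of $(\mathcal A-z)^{-1}g$ at $z_m$ is proportional to $(g,D^{-1}\phi^{(m)})=(U^N,\phi^{(m)})$.

The function $(\mathcal A-z)^{-1}g$ therefore has finitely many poles. It tends to zero on the circles $|z|=(m+\frac12)^3/12$, so it is the sum of its principal parts. It follows that $g$ lies in a finite sum of generalized eigenspaces. Thus $\mathcal P(\mathcal A)g=0$ for some polynomial $\mathcal P\ne0$.

{\bf 3.} This identity extends to complex $x$. Near $x_0$ we have $L=\frac1{12}D^2+(x-x_0)^{-2}+O(1)$. So $L$ maps $(x-x_0)^{-l}$ to
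\[
\big(1-\tfrac1{12}l(l+1)\big)(x-x_0)^{-l-2}
\]
plus less singular terms. Hence $\mathcal A$ raises the order $l$ of a pole by exactly three whenever $l>3$. Now $g$ has a pole of order $2N+1\ge5$. So $\mathcal P(\mathcal A)g$ has a pole of order $2N+1+3\deg\mathcal P$, and it cannot vanish.
\end{proof}

\subsection{Cnoidal waves}
Fix $\nu$ and $\phi^0$ as in Lemma \ref{lemm:kdv}. We put
\[
\Om=k^3w,\qquad\theta=k^3\vt,
\]
and let $(w,\vt)$ vary in a small complex neighborhood of $(w_*,\vt_*)=(\nu/2,-\nu/2)$. At that point $w-\vt=\nu$, which is the frequency of the KdV mode in the moving frame. Also $w=-\vt$, which is the dispersion relation of a long backward wave.

On $L^2_0$ we define the multipliers $\tau,\delta$ and the operator $K$ by
\[
\tau_n=\frac{\om(kn+k^3\vt)}{kn},\qquad
\delta_n=\frac{(c+k^2w/n)^2-\tau_n^2}{k^2},\qquad K=\delta-\tau\Pi A\tau .
\]
Recall that $a=1+k^2A$. A direct substitution shows that $u=u_0+\tau z$ solves \eqref{eig}, provided that the constant $u_0$ and the function $z\in L^2_0$ satisfy
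\begin{equation}\label{system}
Kz=u_0\,\tau\Pi A,\qquad \Big(\frac{\Om^2}{\om(\theta)^2}-a_0\Big)u_0=k^2(A,\tau z).
\end{equation}
The first equation is the same as $(c+k^2w/n)^2z_n=\tau_n(au)_n$ for $n\ne0$. In particular $u\ne0$ unless $u_0$ and $z$ both vanish.

\begin{lemm}\label{lemm:conv}
As $k\to0$, the operator $K$ converges in the norm resolvent sense to
\[
K^0=\Pi L+2(w-\vt)D^{-1},
\]
uniformly in $(w,\vt)$.
\end{lemm}

\begin{proof}
For each $n$ we have $\tau_n\to1$ and $\delta_n\to\delta_n^0:=\sigma+n^2/12+2(w-\vt)/n$. Uniformly in $n$ we have $\tau_n=S(kn)+O(k^2)$. Hence $\tau$ is bounded, and
\[
\operatorname{Re}\delta_n\ge C^{-1}\min(n^2,k^{-2})-C .
\]
So for a large constant $C_1$, both $(\delta+C_1)^{-1}$ and $(\delta+C_1)^{-1}\tau$ converge in norm to the compact operator $(\delta^0+C_1)^{-1}$. The operator $\Pi A\tau$ and its adjoint converge strongly to $\Pi U$. Therefore
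\[
(\delta+C_1)^{-1}\tau\Pi A\tau\to(\delta^0+C_1)^{-1}\Pi U
\]
in norm. A Neumann series now gives $(K+C_1)^{-1}\to(K^0+C_1)^{-1}$.
\end{proof}

At $(w_*,\vt_*)$ the operator $K^0$ is self-adjoint, and zero is a simple isolated eigenvalue. By perturbation theory \cite{Kato}, $K$ has a simple eigenvalue $\kappa(w,\vt)$ near zero, with an eigenvector $\phi$ such that $(\phi,\phi)=1$. On the complement of $\phi$ it has a uniformly bounded inverse $K_\perp^{-1}$. All these objects are holomorphic in $(w,\vt)$, real for real arguments, and uniformly convergent as $k\to0$. Let
\[
B=(A,\tau\phi),\qquad h=\big(A,\ \tau K_\perp^{-1}(\tau\Pi A-B\phi)\big).
\]
We solve the first equation of \eqref{system} on the complement of $\phi$. What remains is a $2\times2$ system for $u_0$ and $(z,\phi)$. Its determinant is \eqref{det}, with
\begin{equation}\label{entries}
d_1=\kappa,\qquad d_2=\frac{\Om^2}{\om(\theta)^2}-a_0-k^2h,\qquad e=kB .
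\end{equation}

The limit $d_1^0$ depends only on $w-\vt$. By \eqref{kdvmode}, its derivative at $\nu$ is $2(D^{-1}\phi^0,\phi^0)=-E/\nu$. The other limit is $d_2^0=w^2/\vt^2-1$. So Lemma \ref{lemm:two} applies, with
\begin{equation}\label{Plong}
\Lambda_1(\xi,s)=-\frac E\nu(\xi-s),\qquad\Lambda_2(\xi,s)=\frac4\nu(\xi+s),\qquad P=\frac{4E}{\nu^2}.
\end{equation}

\section{Expansions of the off-diagonal entries}

The reductions of Section 3 apply to $V_\To$ as well as to $V$, at the same resonance. By Lemma \ref{lemm:toda} and Lemma \ref{lemm:two} (ii), in both regimes
\begin{equation}\label{todazero}
e^\To=0\quad\text{at the common zero of }d_1^\To\text{ and }d_2^\To,
\end{equation}
as soon as $\eps$ or $k$ is small enough. We now compare $V$ with $V_\To$.

\begin{prop}\label{prop:esmall}
For the waves of small amplitude,
\[
e'=-\frac{\gamma\,\om(\theta_*)\,\om(p_*)}{2^NN!}\,\eps^N\big(1+o(1)\big).
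\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:small} and \eqref{defN},
\[
a-a^\To=\frac{\gamma}{N!}\,\eps^N\cos^Nx+O(\eps^{N+1}),\qquad M-M^\To=O(\eps^N).
\]
The off-diagonal blocks in \eqref{schur} are $O(\eps)$. So the second term of \eqref{schur} differs from that of the Toda lattice by $O(\eps^{N+1})$. The term $(\Om+\mu D)^2$ is diagonal, and the $N$-th Fourier coefficient of $\cos^Nx$ is $2^{-N}$. Hence, uniformly in $(\Om,\theta)$,
\[
d_j-d_j^\To=O(\eps^N),\qquad e-e^\To=-\om(\theta)\,\om(\theta+Nk)\,\frac{\gamma\,\eps^N}{2^NN!}+O(\eps^{N+1}).
\]
By Lemma \ref{lemm:two} (i), the two common zeros are at distance $O(\eps^N)$. Since $\nabla e^\To=O(\eps)$, it follows from \eqref{todazero} that $e^\To=O(\eps^{N+1})$ at the common zero of $d_1$ and $d_2$.
\end{proof}

For the cnoidal waves a direct comparison is not enough. The change in the eigenvector $\phi$ has the same size $k^{2N-2}$ as the term that we are looking for. The next identity gains a factor $k^2$.

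\begin{lemm}\label{lemm:identity}
Suppose that $\kappa(w,\vt)=0$, and let $\chi=\tau\phi$. Then
\begin{equation}\label{identity}
(f,\chi)=-k^2\mathcal J,\qquad \mathcal J=(A\,\Pi f,\chi)+\frac{(\rho\,\Pi f,\,a\chi)}{2(\vt-w/c)} .
\end{equation}
Here $\rho$ is a Fourier multiplier that does not depend on $V$. It is holomorphic in $(w,\vt)$, and $|\rho_n|\le Cn^2$ uniformly in $k$.
\end{lemm}

\begin{proof}
The equation $K\phi=0$ gives $\chi_0=0$ and
\[
\chi_n=m_n(a\chi)_n\quad(n\ne0),\qquad m_n=\frac{\tau_n^2}{(c+k^2w/n)^2}.
\]
By \eqref{waveY} we have $Y_n=m_n^0f_n$, where $m_n^0=S(kn)^2/c^2$. By \eqref{YfA} we have $Df=a\,DY$. The symmetry of multiplication by $a$ gives $(Df,\chi)=(DY,a\chi)$. In other words,
\begin{equation}\label{sum}
\sum_{n\ne0}n\,(m_n-m_n^0)\,f_n\,(a\chi)_n=0 .
\end{equation}
Now
\[
c^2m_n=\Big(\frac{1+k^2\vt/n}{1+k^2w/(cn)}\Big)^2S(kn+k^3\vt)^2 .
\]
The first factor is $1+2k^2(\vt-w/c)/n+O(k^4/n^2)$. The function $S^2$ is even, and its second derivative is bounded on a horizontal strip. So the second factor is $S(kn)^2+O(k^4|n|)$, and $S(kn)^2=1+O(k^2n^2)$. Therefore
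\[
c^2n\,(m_n-m_n^0)=2k^2(\vt-w/c)+k^4\rho_n,\qquad|\rho_n|\le Cn^2 .
\]
We insert this into \eqref{sum} and use $(\Pi f,a\chi)=(f,\chi)+k^2(A\,\Pi f,\chi)$. This gives \eqref{identity}.
\end{proof}

\begin{prop}\label{prop:elong}
For the cnoidal waves,
\[
e'=\frac{\gamma\,(U^N,\phi^0)}{N!\,\alpha^N}\,k^{2N-1}\big(1+o(1)\big).
\]
\end{prop}

\begin{proof}
Let $\eta=k^{2N-2}$. By Proposition \ref{prop:long}, $K-K^\To=-\tau\Pi(A-A^\To)\tau$ has norm $O(\eta)$. So the resolvents of $K$ and $K^\To$ on a small circle around zero differ by $O(\eta)$. Hence $\kappa,\phi,h,d_1,d_2$ differ from their Toda counterparts by $O(\eta)$, uniformly in $(w,\vt)$. By Lemma \ref{lemm:two} (i), the two common zeros are at distance $O(\eta)$.

We apply Lemma \ref{lemm:identity} to each potential at its own common zero. By Cauchy's estimates, $\chi$ and $n^{-2}\rho_n$ are Lipschitz in $(w,\vt)$, uniformly in $k$ and $n$. Also $f-f^\To=O(\eta)$ in $H^2$, and $\vt-w/c$ stays near $-\nu\ne0$. It follows that $\mathcal J-\mathcal J^\To=O(\eta)$.

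For the Toda lattice $f^\To=A^\To$. So \eqref{todazero} gives $-k^2\mathcal J^\To=(A^\To,\chi^\To)=B^\To=0$. Thus $(f,\chi)=O(k^2\eta)$, and
\[
B=(A-f,\chi)+O(k^{2N}).
\]
Finally we use \eqref{defect}, together with $Y\to U$ and $\chi\to\phi^0$ in $L^2$, and recall that $e=kB$.
\end{proof}

\section{Proof of Theorems \ref{theo:main} and \ref{theo:small}}

The assertions about $V_\To$ are Lemma \ref{lemm:toda}. So let $V\ne V_\To$.

For the waves of small amplitude, $e'\ne0$ by Proposition \ref{prop:esmall}. Lemma \ref{lemm:two} (ii) gives an eigenvalue with $\Im\Om=|e'|P^{-1/2}(1+o(1))$. In view of \eqref{Psmall}, this is Theorem \ref{theo:small}.

For the cnoidal waves, take any of the infinitely many $\nu$ of Lemma \ref{lemm:kdv}. Then $e'\ne0$ for small $k$, by Proposition \ref{prop:elong}. Lemma \ref{lemm:two} (ii) and \eqref{Plong} give an eigenvalue with
\[
\Im\Om=k^3\Im w=\big(\Gamma_\nu+o(1)\big)k^{2N+2},
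\]
where
\begin{equation}\label{Gamma}
\Gamma_\nu=\frac{|\gamma|\,|\nu|\,|(U^N,\phi^0)|}{2\,N!\,|\alpha|^N\sqrt E}>0 .
\end{equation}
This proves Theorem \ref{theo:main}. \qed

\medskip

In the frame that moves with the wave, the exponent of the perturbation is $\lambda=-i(\Om-c\theta)$. By \eqref{Plong}, the limit equation \eqref{limit} is $\xi^2=s^2-1/P$. Applying Hurwitz's theorem for $s\neq0$ as well, we obtain the shape of the unstable spectrum.

\begin{coro}
Let $(\Om',\theta')=k^3(w',\vt')$, $\lambda'=-i(\Om'-c\theta')$ and $|s|<1$. For $\theta=\theta'+s\,\Gamma_\nu k^{2N+2}$ there are two exponents
\[
\lambda=\lambda'+\Gamma_\nu k^{2N+2}\Big(is\pm\sqrt{1-s^2}+o(1)\Big).
\]
Thus they lie approximately on a circle centered on the imaginary axis. The number of these isolas tends to infinity as $k\to0$.
\end{coro}

\begin{coro}\label{cor:nonlinear}
Let $X^*(t)$ be one of the unstable waves of Theorem \ref{theo:main} or Theorem \ref{theo:small}. There is $\eta_0>0$ such that \eqref{fpu} has solutions with $\|X(0)-X^*(0)\|_{\ell^2}$ arbitrarily small and $\|X(t)-X^*(t)\|_{\ell^2}\ge\eta_0$ for some $t>0$.
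\end{coro}

\begin{proof}
Let $t_0=k/\mu$, so that $X^*_{j+1}(t_0)=X^*_j(0)$. Let $\mathcal F$ map the perturbation at time $0$ to the perturbation at time $t_0$, shifted by one site. This is a smooth map near the origin of $\ell^2$, and $\mathcal F(0)=0$.

The unstable solution of \eqref{eig} provides a bounded sequence $Z\ne0$ such that $\mathcal F'(0)Z=\zeta Z$, where $\zeta=e^{i(\theta-\Om t_0)}$ and $|\zeta|>1$. Conjugation by the weight $e^{-b|j|}$ changes the linearized system and the shift by $O(b)$ in operator norm. So $e^{-b|j|}Z_j$ is an approximate eigenvector in $\ell^2$ as $b\to0$. Hence $\mathcal F'(0)$ has spectral radius greater than one. A fixed point of a $C^2$ map with this property is unstable \cite[Theorem 5.1.5]{Henry}.
\end{proof}

\section{Proof of Theorem \ref{theo:charges}}

Since $V\ne V_\To$, the analytic function $(\log V'')''$ is not identically zero. So it is nonzero at some point $r_0$ arbitrarily close to $0$. The class \eqref{density} is preserved when we re-expand around the constant state $(r_0,0)$. By analyticity it suffices to prove the theorem near that state. After subtracting an affine function from $V$ and rescaling time, we may therefore assume that
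\[
\beta:=V''''(0)\ne\alpha^2 .
\]

The plane waves of the harmonic lattice are $W(y)e^{-2it\sin y}$, where
\[
W(y)_j=(1,-e^{-iy})\,e^{2iyj},\qquad y\in\Rr/2\pi\Zz .
\]
The waves $W(y)$ and $W(y+\pi)$ span the states of wave number $2y$. We call $(y_1,\dots,y_4)$ a {\it resonant quartet} if
\[
\sum y_i=\pi,\qquad\sum\sin y_i=0,\qquad\sin y_i\ne0,\qquad\sin(y_i+y_l)\ne0\quad(i\ne l).
\]
The resonance \eqref{res} with $N=2$ is of this kind. The following identity is known in the kinetic theory of phonons \cite{MLL}. We include a proof.

\begin{lemm}\label{lemm:quartet}
For a resonant quartet, let $s_{il}=(\sin y_i+\sin y_l)/\sin(y_i+y_l)$. Then $s_{il}^2\ne1$ and
\[
\frac1{s_{12}^2-1}+\frac1{s_{13}^2-1}+\frac1{s_{23}^2-1}=-1 .
\]
\end{lemm}

\begin{proof}
Let $t_i=\tan(y_i/2)$. Then
\[
s_{il}^2-1=\frac{\sin y_i\sin y_l}{\cos^2\frac12(y_i+y_l)}=\frac{4t_it_l}{(1-t_it_l)^2}.
\]
Let $e_1,e_2,e_3$ be the elementary symmetric functions of $t_1,t_2,t_3$. The sum in the lemma equals $\frac14(e_1/e_3+e_2)-\frac32$. On the other hand, $\sin y_4=\sin(y_1+y_2+y_3)$, so that
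\[
0=\tfrac12\prod_{i=1}^3(1+t_i^2)\sum_{i=1}^4\sin y_i=(e_1+e_1e_2-3e_3+e_2e_3)+(1-e_2)(e_1-e_3).
\]
The right side is $2(e_1+e_2e_3-2e_3)$. Hence $e_1/e_3+e_2=2$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theo:charges}.}

{\bf 1.} If $X$ is a finite sum of plane waves, let $Q(X)$ be the mean over $j$ of $q(X_{\cdot+j})$, and let $Q_m$ be its part of degree $m$. The {\it symbol} of $Q_m$ is its $m$-th derivative evaluated at $W(y_1),\dots,W(y_m)$. It vanishes unless $\sum y_i\in\pi\Zz$. On that set it is continuous, because $K_m$ is summable. It determines $Q_m$.

The time derivative of $q$ along \eqref{fpu} also has summable coefficients in each degree. By assumption its symbols vanish when all the $y_i$ are rational multiples of $\pi$. So they vanish identically. Thus $Q$ is conserved, order by order, along finite sums of plane waves with arbitrary wave numbers.

The part $Q_1$ is a combination of the mean stretch and the mean velocity, which are conserved. We subtract it together with $Q_0$. The lowest remaining part $Q_m$ is conserved by the harmonic flow, so its symbol vanishes wherever $\sum\sin y_i\ne0$. If $m\ge3$, such points are dense in the set $\sum y_i\in\pi\Zz$. Therefore
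\begin{equation}\label{lowest}
Q_0=Q_1=Q_2=0\quad\text{implies}\quad Q=0 .
\end{equation}
For $m=2$ the symbol vanishes on $y_1+y_2=\pi$. On $y_1+y_2=0$ it is an even continuous function $F(y_1)$. For the energy, $F$ is a nonzero constant. In view of \eqref{lowest}, it remains to prove that $F$ is always constant.

{\bf 2.} Take a resonant quartet, and put $\om_i=2\sin y_i$. We solve \eqref{fpu} formally in powers of $\eps_1,\dots,\eps_4$, modulo the squares $\eps_i^2$, starting from
\[
\sum_i\eps_iW(y_i)e^{-i\om_it}.
\]
For the coefficient of $\eps_i\eps_l$ we take the bounded plane wave whose stretch has amplitude $\alpha/(s_{il}^2-1)$. By Lemma \ref{lemm:quartet}, the coefficient of $\eps_1\eps_2\eps_3$ in $V'(r)-r$ then has amplitude
\[
\beta+\alpha^2\Big(\frac1{s_{12}^2-1}+\frac1{s_{13}^2-1}+\frac1{s_{23}^2-1}\Big)=\beta-\alpha^2 .
\]
It has wave number $-2y_4$ and frequency $-\om_4$. So the corresponding Fourier coefficient of the stretch obeys $\ddot r=-\om_4^2\big(r+(\beta-\alpha^2)e^{i\om_4t}\big)$. The coefficient of $\eps_1\eps_2\eps_3$ in the solution is therefore
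\[
\tfrac i2(\beta-\alpha^2)\,\om_4\,t\,W(-y_4)e^{i\om_4t}
\]
plus a term that is bounded in time. The other three triples are treated in the same way.

Since $Q_1=0$, these terms determine the coefficient of $\eps_1\eps_2\eps_3\eps_4$ in $Q$. It equals
\[
\tfrac i2(\beta-\alpha^2)\,t\sum_i\om_iF(y_i)
\]
plus a bounded function of $t$, and it must be constant. Hence the odd function $G(y)=F(y)\sin y$ satisfies
\begin{equation}\label{collision}
\sum_{i=1}^4G(y_i)=0\qquad\text{for every resonant quartet.}
\end{equation}

{\bf 3.} Solutions of \eqref{collision} are called collisional invariants, and they were classified in \cite{LS}. For our $G$ there is a short argument. Fix $y\in(0,\pi)$, and for small $b\ne0$ consider
\[
(y,\ -y-b,\ \pi+b_1,\ b_2),\qquad b_1+b_2=b .
\]
The condition $\sum\sin y_i=0$ reads $\sin y-\sin(y+b)-\sin b_1+\sin b_2=0$. By the implicit function theorem it has a solution
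\[
b_1=\tfrac12(1-\cos y)\,b+O(b^2),\qquad b_2=\tfrac12(1+\cos y)\,b+O(b^2),
\]
and this gives a resonant quartet. By \eqref{collision} and the continuity of $F$,
\[
G(y+b)-G(y)=F(0)\,b_2-F(\pi)\,b_1+o(b).
\]
So $G$ is differentiable on $(0,\pi)$, and
\[
G'(y)=\tfrac12F(0)(1+\cos y)-\tfrac12F(\pi)(1-\cos y).
\]
Since $G(0)=G(\pi)=0$, integration over $(0,\pi)$ gives $F(0)=F(\pi)$. Then $G(y)=F(0)\sin y$, so that $F$ is constant. \qed

\begin{thebibliography}{99}

\bibitem{ABS} J. Angulo Pava, J. L. Bona and M. Scialom. Stability of cnoidal waves. {\it Adv. Differential Equations} 11 (2006).

\bibitem{BCP} G. Benettin, H. Christodoulidi and A. Ponno. The Fermi--Pasta--Ulam problem and its underlying integrable dynamics. {\it J. Stat. Phys.} 152 (2013).

\bibitem{BCMV} M. Berti, L. Corsi, A. Maspero and P. Ventura. Infinitely many isolas of modulational instability for Stokes waves. arXiv:2405.05854.

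\bibitem{BMR} M. Berti, A. Maspero and A. M. Radakovic. McLean resonances and 3d spectral instability of Stokes waves. arXiv:2607.01939.

\bibitem{BD} N. Bottman and B. Deconinck. KdV cnoidal waves are spectrally stable. {\it Discrete Contin. Dyn. Syst.} 25 (2009).

\bibitem{BdR} E. Bukieda and B. de Rijk. Nonlinear stability of periodic waves in the Korteweg--de Vries equation under localized perturbations. arXiv:2607.08401.

\bibitem{CNS} R. P. Creedon, H. Q. Nguyen and W. A. Strauss. Transverse instability of Stokes waves at finite depth. arXiv:2408.07169.

\bibitem{DH} W. Dreyer and M. Herrmann. Numerical experiments on the modulation theory for the nonlinear atomic chain. {\it Phys. D} 237 (2008).

\bibitem{DO} C. F. Driscoll and T. M. O'Neil. Explanation of instabilities observed on a Fermi--Pasta--Ulam lattice. {\it Phys. Rev. Lett.} 37 (1976).

\bibitem{FPUT} E. Fermi, J. Pasta and S. Ulam, with M. Tsingou. Studies of nonlinear problems, I. Los Alamos report LA-1940, 1955.

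\bibitem{FV} A.-M. Filip and S. Venakides. Existence and modulation of traveling waves in particle chains. {\it Comm. Pure Appl. Math.} 52 (1999).

\bibitem{Fla} H. Flaschka. The Toda lattice. II. Existence of integrals. {\it Phys. Rev. B} 9 (1974).

\bibitem{FML} G. Friesecke and A. Mikikits-Leitner. Cnoidal waves on Fermi--Pasta--Ulam lattices. {\it J. Dynam. Differential Equations} 27 (2015).

\bibitem{FP} G. Friesecke and R. L. Pego. Solitary waves on FPU lattices, I--IV. {\it Nonlinearity} 12 (1999), 15 (2002), 17 (2004).

\bibitem{GS} I. C. Gohberg and E. I. Sigal. An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e. {\it Math. USSR-Sb.} 13 (1971).

\bibitem{HK} A. Henrici and T. Kappeler. Global Birkhoff coordinates for the periodic Toda lattice. {\it Nonlinearity} 21 (2008).

\bibitem{Henry} D. Henry. {\it Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Math. 840, Springer, 1981.

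\bibitem{Iooss} G. Iooss. Travelling waves in the Fermi--Pasta--Ulam lattice. {\it Nonlinearity} 13 (2000).

\bibitem{Kato} T. Kato. {\it Perturbation Theory for Linear Operators}. Springer, 1966.

\bibitem{LS} J. Lukkarinen and H. Spohn. Anomalous energy transport in the FPU-$\beta$ chain. {\it Comm. Pure Appl. Math.} 61 (2008).

\bibitem{MS} R. S. MacKay and P. G. Saffman. Stability of water waves. {\it Proc. Roy. Soc. London Ser. A} 406 (1986).

\bibitem{MLL} C. B. Mendl, J. Lu and J. Lukkarinen. Thermalization of oscillator chains with onsite anharmonicity and comparison with kinetic theory. {\it Phys. Rev. E} 94 (2016). See also J. Lukkarinen, Kinetic theory of phonons in weakly anharmonic particle chains, in {\it Thermal Transport in Low Dimensions}, Lecture Notes in Phys. 921, Springer, 2016.

\bibitem{Miz} T. Mizumachi. Asymptotic stability of lattice solitons in the energy space. {\it Comm. Math. Phys.} 288 (2009).

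\bibitem{PR} P. Poggi and S. Ruffo. Exact solutions in the FPU oscillator chain. {\it Phys. D} 103 (1997).

\bibitem{SW} G. Schneider and C. E. Wayne. Counter-propagating waves on fluid surfaces and the continuum limit of the Fermi--Pasta--Ulam model. In {\it International Conference on Differential Equations (Berlin, 1999)}, World Scientific, 2000.

\bibitem{Spohn} H. Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. {\it J. Stat. Phys.} 154 (2014).

\bibitem{Toda} M. Toda. Vibration of a chain with nonlinear interaction. {\it J. Phys. Soc. Japan} 22 (1967).

\bibitem{Yam} R. Yamilov. Symmetries as integrability criteria for differential difference equations. {\it J. Phys. A} 39 (2006).

\bibitem{ZK} N. J. Zabusky and M. D. Kruskal. Interaction of ``solitons'' in a collisionless plasma and the recurrence of initial states. {\it Phys. Rev. Lett.} 15 (1965).

\bibitem{ZS} V. E. Zakharov and E. I. Schulman. On additional motion invariants of classical Hamiltonian wave systems. {\it Phys. D} 29 (1988).

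\end{thebibliography}

\end{document}
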